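\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hc}{\mathcal{H}^1}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Ms}{\mathscr{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vr}{\varrho}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}

\title{Rectifiability and $8\pi$ quantization of filament blowup\\ for the three-dimensional Keller-Segel system}
\author{Claude}
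\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the finite-time singularities of the three-dimensional parabolic-elliptic Keller-Segel system along which the free energy stays bounded. No symmetry, rate or profile is assumed. We prove that the blowup set is rectifiable, and that the mass deposited on it has line density exactly $8\pi$ at almost every point. In particular, its length is at most $M/8\pi$, where $M$ is the total mass. The main difficulty is that a thin filament carries an unbounded tension. We handle it by slicing a nonnegative stress tensor, by a virial identity on a length scale adapted to the tension, and by a free energy inequality with a cutoff that recedes faster than energy can enter.
\end{abstract}

\section{Introduction}
\subsection{Problem Setup}
This paper concerns the Cauchy problem
\begin{equation}\label{KS}
\partial_t u=\nabla\cdot(\nabla u-u\nabla\Phi),\qquad \Phi=G*u,\qquad G(x)=\frac1{4\pi|x|},\qquad x\in\R^3, \tag{3dKS}
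\end{equation}
which describes chemotactic aggregation as well as self-gravitating Brownian particles. We take $0\le u_0\in L^1\cap L^\infty$ with mass $M>0$ and finite second moment. There is a unique maximal solution on an interval $[0,T)$. It is smooth and positive for $t>0$, is bounded on compact time intervals, and has mass $M$. Its free energy and its dissipation,
\[
\Fc(t)=\int u\Big(\log u-\frac12\Phi\Big),\qquad \Dc(t)=\int u|v|^2,\qquad v:=\nabla(\Phi-\log u),
\]
satisfy $\Fc'=-\Dc$, and the equation reads $\partial_tu+\nabla\cdot(uv)=0$. See \cite{CCE} for background.

We assume that $T<\infty$. The \emph{blowup set} $\Sigma$ consists of the points $x$ such that $u$ is unbounded in every neighborhood of $(x,T)$. The blowup is of type I if $(T-t)\|u(t)\|_{L^\infty}$ is bounded, and of type II otherwise. Hou, Nguyen and Song \cite{HNS} constructed axisymmetric solutions that deposit the mass $8\pi$ per unit length on a circle. We ask how much of this picture is forced by the equation: on which sets can a general solution concentrate, and with what density?

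\subsection{Previous Results}
\textbf{The case $d=2$.} In bounded planar domains, Senba and Suzuki \cite{SS} proved that a blowup solution converges to an integrable function plus finitely many Dirac masses. The quantization of these masses in units of $8\pi$, and its relation with the free energy, were studied by Suzuki \cite{Su1,Su2}. The unit $8\pi$ is the mass of the steady state $U(y)=8(1+|y|^2)^{-2}$. Solutions concentrating one copy of $U$ are analyzed in \cite{RS,CGMN1}, a collision of two copies is constructed in \cite{CGMN3}, and radial dynamics are classified in \cite{BC}.

\noindent\textbf{The case $d\ge3$.} Most results describe radial solutions (for example \cite{SW,CS}) or particular mechanisms. These include stable self-similar blowup \cite{GS,LZ}, the collapse of a spherical shell to a Dirac mass \cite{CGMN2}, and the rings of \cite{HNS}, whose cross-section is a rescaling of $U$. Buseghin, D\'avila, del Pino and Musso \cite{BDPM} obtained several coaxial rings and a refined rate. Without symmetry, \cite{DIE} bounds by $d-2$ the dimension of the set of those blowup points that satisfy additional conditions on the pattern and the rate of concentration. For the stationary equation $-\Delta\Phi=e^\Phi$, partial regularity and compactness are studied in \cite{DL,DH,FWWW}. We know of no earlier result on the rectifiability of $\Sigma$, or on the value of the line density, for solutions of \eqref{KS} without symmetry.

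\subsection{Statement of the Result}
By \emph{length} we mean the Hausdorff measure $\Hc$. A set is \emph{rectifiable} if countably many $C^1$ curves cover it up to a set of zero length.

\begin{theorem}[Structure of blowup with bounded free energy]\label{main}
Let $u$ be a solution as above with $T<\infty$, and assume that
\begin{equation}\label{H}
\inf_{t<T}\Fc(t)>-\infty.
\end{equation}
Then $u(t)\,dx$ converges narrowly to a measure $\mu$ as $t\to T$, and the following hold.
\begin{itemize}
\item Geometry of the blowup set: $\Sigma$ is compact and rectifiable, and $8\pi\,\Hc(\Sigma)\le M$.
\item Quantization of the line density:
\[
\mu=u_*\,dx+8\pi\,\Hc|_\Sigma+\mu_0 .
\]
Here $u_*\in L^1$ is smooth outside $\Sigma$, and the measure $\mu_0\ge0$ has no atoms and is carried by a subset of $\Sigma$ of zero length.
\item Behavior at the parabolic scale: for $\Hc$-almost every $x\in\Sigma$ there is a line $L_x$ through the origin, tangent to $\Sigma-x$, such that in the sense of measures
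\[
(T-t)\,u\big(x+\sqrt{T-t}\,y,t\big)\,dy\rightharpoonup 8\pi\,\Hc|_{L_x}\quad\text{as }t\to T.
\]
\end{itemize}
\end{theorem}

\noindent\textbf{Comments on the result.}

\noindent\textit{(i) Universality of the ring.} Under \eqref{H}, every blowup on a set of positive length is of type II. At almost every point it has the same limit at the parabolic scale as the ring of \cite{HNS}. No other density occurs, not even another multiple of $8\pi$.

\noindent\textit{(ii) Exclusion of shapes.} Without diffusion, patches collapse onto skeletons of codimension one \cite{BLL}. The problem of excluding such shapes for \eqref{KS} is raised in \cite{HNS}. Under \eqref{H}, Theorem \ref{main} excludes surfaces, curves of infinite length, purely unrectifiable sets of positive length, and curves with nonconstant density. It does not decide whether curves can branch, or whether noncircular curves occur.

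\noindent\textit{(iii) The hypothesis.} Condition \eqref{H} says that $\int_0^T\Dc\,dt<\infty$. It cannot simply be dropped, since the solutions of \cite{CGMN2} form an atom. The collision in \cite{CGMN3} also suggests that rings of density $16\pi$ exist when $\Fc\to-\infty$. For a ring of thickness $\lambda(t)$, the asymptotics of \cite{HNS} formally give $\Dc\approx\lambda^2/(T-t)^2$ up to logarithms, which is integrable for their rate. We neither prove nor use this last observation.

\noindent\textit{(iv) The remainder.} The measure $\mu_0$ vanishes if $\sup_{x,r}r^{-1}\int_{B_r(x)}u(t)$ is bounded along a sequence $t\to T$. We do not know whether it always vanishes.

\noindent\textit{(v) Origin of the tools.} The symmetrized weak formulation is standard \cite{SS}, and its expression through a stress is due to Irving and Kirkwood \cite{IK}. The passage from a regularity criterion to a bound on $\Hc(\Sigma)$ follows \cite{CKN}, and the absorption in Lemma \ref{clear} is of the kind used in \cite{Si}. Normalized stresses appear in \cite{AS}. Lemma \ref{hull} is analogous to White's maximum principle for area blowup sets \cite{Wh}, and the use of gaps in projections goes back to Marstrand \cite{Mar}. Proposition \ref{coer} takes the place of the planar logarithmic Hardy-Littlewood-Sobolev inequality \cite{CL}.

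\medskip
\noindent\textbf{Notation and conventions.} We write $x=(x',x_3)$, $B_r=B_r(0)$ and $u(B)=\int_Bu$. The $x_3$-axis is $L$, and $\lambda_\theta:=\theta\Hc|_L$. The rescaling of a measure is $\nu_{x,r}(B)=r^{-1}\nu(x+rB)$, so that $u_{x,r}(y)=r^2u(x+ry)$. We use the scale-invariant quantities
\begin{gather*}
A(x,r)=\int\frac{r\,u(y)\,dy}{(r+|y-x|)^2},\qquad D(x,r)=r\int_{B_r(x)}u|v|^2,\\
W(x,r)=\frac1r\iint_{B_r(x)\times B_r(x)}\frac{u(y)u(\bar y)}{8\pi|y-\bar y|}\,dy\,d\bar y .
\end{gather*}
Applied to $u(t)$, they are written $A(x,t,r)$, and so on. Let $\Ms$ be the space of measures $\nu\ge0$ for which $(1+|y|)^{-2}\nu$ is finite, with the metrizable topology of narrow convergence of $(1+|y|)^{-2}\nu$. The quantity $A$ extends continuously to $\Ms$. We fix a smooth cutoff $\chi=\chi(x')\in[0,1]$, equal to $1$ for $|x'|\le1/20$ and to $0$ for $|x'|\ge1/10$, and the hat function $\Lambda(z)=(1-|z|)_+$. The notation $a\lesssim b$ means $a\le Cb$. In arguments with sequences we often omit the index $n$, and estimates are meant for large $n$, with constants independent of $n$.

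\subsection{Strategy of the Proof}
\textit{Step 1: The stress tensor.} Locally the flux $uv$ is the divergence of $S-uI$, where $S$ is a nonnegative matrix. A filament of thickness $\lambda$ has a tension of order $|\log\lambda|$, so $S$ cannot be bounded by the mass. However, the stress across a plane is almost independent of the plane. This bounds $S$ where the mass is small, and gives a regularity criterion.

\noindent\textit{Step 2: Rectifiability.} Near an exposed point of a rescaled limit of $\Sigma$ the stress would be bounded, and then so would the entropy. Hence these limits have no exposed points. This is incompatible with the gaps in the projections of a purely unrectifiable set.

\noindent\textit{Step 3: The density is at most $8\pi$.} In the planar virial identity, any bending of the filament produces an error proportional to the tension. We therefore work on a piece that is longer than the parabolic scale by about the square root of the tension. There the tension term has a favorable sign and forces the filament to follow a chord.

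\noindent\textit{Step 4: The density is at least $8\pi$.} A filament of smaller density has free energy at least $c|\log(T-t)|$ per unit length, whatever its inner structure. This energy might come from other parts of $\Sigma$, about which we know nothing. We rule this out with a cutoff that solves an upwind scheme driven by the local dissipation.

Section \ref{sec2} contains the estimates at a fixed time, and Section \ref{sec3} the proof of rectifiability. Section \ref{sec4} determines the density and completes the proof. The appendix contains one potential estimate and the facts (G1)--(G3) from geometric measure theory that we use.

\section{Properties of the Stress Tensor}\label{sec2}
In this section $u$ is any smooth positive function in $L^1\cap L^\infty(\R^3)$, called a \emph{density}, with its associated $\Phi$ and $v$. We work at unit scale and abbreviate
\[
A=A(0,1),\quad D=D(0,4),\quad W=W(0,4),\quad Y=A+W+(AD)^{1/2},\quad J=1+D^{1/2}.
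\]
Constants may depend on an upper bound for $A$. All statements can be translated and rescaled.

\subsection{The Stress Identity and the Entropy}
Put $\bar u=u\one_{B_4}$, $P=G*\bar u$, $f=ue^{-P}\le u$ and $\tilde v=-\nabla\log f$. On $B_3$ we have $|v-\tilde v|\lesssim A$, so
\begin{equation}\label{force}
\int_{B_3}u|\tilde v|^2\lesssim A+D,\qquad \int_{B_3}u|\tilde v|\lesssim A+(AD)^{1/2}.
\end{equation}
Define a measure on pairs of points, and the direction of a pair, by
\[
d\Pi=\frac{\bar u(x)\bar u(y)}{8\pi|x-y|}\,dx\,dy,\qquad\omega=\frac{x-y}{|x-y|}.
\]
The stress is obtained by spreading $\omega\otimes\omega\,d\Pi$ uniformly over the segment $[x,y]$:
\[
S(x)=\int_0^1\!\!\int\frac{\xi\otimes\xi}{8\pi|\xi|^3}\,\bar u(x+s\xi)\,\bar u(x-(1-s)\xi)\,d\xi\,ds,\qquad\sigma=\operatorname{tr}S .
\]
It is continuous and positive semidefinite, and $\int\sigma=4W=\frac12\int\bar uP=\frac12\int|\nabla P|^2$. We write $S_{ee}=e\cdot Se$.

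Let $X$ be a Lipschitz vector field with compact support in $B_3$. Symmetrization in $(x,y)$ gives $\int uX\cdot\nabla P=-\int\nabla X:S$. Therefore
\begin{equation}\label{stress}
\int\nabla X:(S-uI)=-\int uX\cdot\tilde v .
\end{equation}
The pairs with $|x-y|\ge\rho$ have $\Pi$-measure at most $CA^2/\rho$. Hence, if $B_\rho(x)\subset B_4$,
\begin{equation}\label{compare}
\rho W(x,\rho)\le\int_{B_\rho(x)}\sigma,\qquad\int_{B_{\rho/2}(x)}\sigma\le\rho W(x,\rho)+\frac{CA^2}\rho .
\end{equation}

Given a smooth cutoff $\zeta\in[0,1]$ and a unit vector $e$, we define the slices
\[
s_e(z)=\int_{\{x\cdot e=z\}}\zeta S_{ee},\qquad m_e(z)=\int_{\{x\cdot e=z\}}\zeta u .
\]
\begin{lemma}[Slices of the stress]\label{slice}
Let $I$ be an open interval such that $\supp\zeta\cap\{x\cdot e\in I\}$ is relatively compact in $B_3$. Then
\[
\osc_I\,(s_e-m_e)\le\int_{\{x\cdot e\in I\}}|\nabla\zeta|(\sigma+u)+\int_{B_3}u|\tilde v| .
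\]
In particular, for every Borel set $Z\subset\R$,
\begin{equation}\label{slab}
\int_{B_2\cap\{x\cdot e\in Z\}}S_{ee}\le CY|Z|+u\big(B_3\cap\{x\cdot e\in Z\}\big).
\end{equation}
\end{lemma}
\begin{proof}
Take $X=\zeta\,h(x\cdot e)\,e$ in \eqref{stress}, with $h\in C_c^1(I)$ and $|h|\le1$. This bounds the total variation of $s_e-m_e$ on $I$. If $\zeta\in C_c^\infty(B_3)$ equals $1$ on $B_2$ and $I=\R$, we get $s_e\le m_e+CY$, which implies \eqref{slab}.
\end{proof}

\begin{lemma}[Entropy]\label{entropy}
We have $\|f\|_{L^3(B_3)}\lesssim A+D$ and
\[
\int_{B_2}uf^{1/4}+\int_{B_2}u\log(2+u)\lesssim Y .
\]
In particular, if $u_n\to\nu$ in $\Ms$ with $Y$ bounded, then $\nu$ is absolutely continuous in $B_2$.
\end{lemma}
\begin{proof}
Since $|\nabla\sqrt f|^2=\frac14f|\tilde v|^2$ and $f\le u$, \eqref{force} gives $\|\sqrt f\|_{H^1(B_3)}^2\lesssim A+D$. The first bound is then the Sobolev inequality. With $\zeta$ as at the end of the last proof,
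\[
\int\zeta u\sqrt f=\int\nabla P\cdot\nabla(\zeta\sqrt f)\lesssim W^{1/2}(A+D)^{1/2}.
\]
By Cauchy-Schwarz, $\int_{B_2}uf^{1/4}\lesssim(AW)^{1/4}(A^2+AD)^{1/4}\lesssim Y$. Finally, $\log(2+u)\lesssim1+P+f^{1/4}$.
\end{proof}

\subsection{Regions of Small Mass}
The \emph{scale} of a pair $(x,y)$ is the number $\rho\in2^{\mathbb Z}$ with $\rho/2\le|x-y|<\rho$. Given $\eta\in(0,1]$, we call the pair \emph{dense} if $u(B_\rho(x))>\eta\rho$, and \emph{sparse} otherwise. For fixed $x$, let $\Omega_x$ be the set of $y$ such that $u(y)\le u(x)$ and $(x,y)$ is sparse of scale at most $2$. Then
\begin{equation}\label{sparse}
\int_{\Omega_x}\frac{u(y)}{|x-y|}\,dy\lesssim\sum_{\rho\le2}\min\{\eta,\rho^2u(x)\}\lesssim\eta\log\Big(2+\frac{u(x)}\eta\Big).
\end{equation}

\begin{lemma}[Small mass bounds the stress]\label{clear}
There is $\eps_0>0$ such that $A\le\eps_0$ implies $W(0,1)\lesssim A+(AD)^{1/2}$.
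\end{lemma}
\begin{proof}
\underline{A first estimate.} We claim that if $A\le1$, there is a set $V\subset B_3$ such that
\begin{equation}\label{first}
W(0,1)\lesssim A^{1/3}Y+u(V),\qquad|V|\lesssim A^{1/2}.
\end{equation}
Take $\eta=A^{1/2}$. By symmetry it suffices to consider pairs in $B_1\times B_1$ with $u(y)\le u(x)$. By \eqref{sparse} and Lemma \ref{entropy}, the sparse pairs contribute at most $C\eta\log(2/\eta)Y\lesssim A^{1/3}Y$. By Vitali's lemma, the segments of the dense pairs lie in a union of balls whose radii have sum at most $CA/\eta$. The projections of this union on the coordinate axes have measure at most $CA^{1/2}$. Applying \eqref{slab} to them and adding the three inequalities proves \eqref{first}.

\underline{Absorption.} Apply the one-dimensional maximal inequality to the distribution of $|x|$ under $\bar u$. It gives $\ell\in(2,3)$ with $\bar u(\{||x|-\ell|<d\})\lesssim Ad$ for all $d>0$. For $x\in B_\ell$ put $d_x=(\ell-|x|)/8$. Then $\bar u(B_\rho(x))\lesssim A\rho$ for $\rho\ge d_x$, so $A(x,d_x)\lesssim A$. Also $D(x,4d_x)\le D$.

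The number $W_*=\sup_{x\in B_\ell}W(x,d_x)$ is finite because $u$ is bounded. Cover $B_{4d_x}(x)$ by a bounded number of balls $B_{d_x/4}(y)$ with centers in it. These centers have $d_x/2\le d_y\le 3d_x/2$. Treating separately the pairs at distance at least $d_x/4$, we find $W(x,4d_x)\lesssim W_*+A^2$. Thus \eqref{first}, at center $x$ and scale $d_x$, gives
\[
W_*\lesssim A^{1/3}W_*+A+(AD)^{1/2}.
\]
For small $\eps_0$ the first term is absorbed. The same covering argument gives $W(0,1)\lesssim W_*+A^2$.
\end{proof}

\begin{corollary}\label{off}
If $u_n\to\nu$ in $\Ms$ and $K\subset B_3\setminus\supp\nu$ is compact, then $\int_K\sigma\le C(K,\nu)J$.
\end{corollary}
\begin{proof}
For $y\in K$, the value of $A(y,\rho)$ for the measure $\nu$ tends to $0$ with $\rho$. Apply Lemma \ref{clear} and \eqref{compare} in finitely many small balls.
\end{proof}

\begin{lemma}[Decay]\label{decay}
There are $\vartheta\in(0,1)$ and $\eps_1>0$ such that $A(x,r)+D(x,r)\le\eps\le\eps_1$ implies $A(x,\vartheta r)\le\eps/10$.
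\end{lemma}
\begin{proof}
Take $x=0$ and $r=16$. Lemma \ref{clear} at scale $4$ gives $Y\lesssim\eps$. For the set $V$ in \eqref{first} and any $s>0$,
\[
u(V)\le\frac1s\int\bar uP+e^s\int_Vf\lesssim\frac\eps s+e^s\eps^{4/3}.
\]
With $e^s=\eps^{-1/6}$, \eqref{first} gives $W(0,1)\lesssim\eps/|\log\eps|$. In $B_{1/2}$ we have $P\le G*(u\one_{B_1})+C\eps$. Hence $u(B_{1/2}\cap\{P>1\})\lesssim\eps/|\log\eps|$, while $u\le3f$ on the rest of $B_{1/2}$. By H\"older's inequality and $\|f\|_{L^3(B_3)}\lesssim\eps$,
\[
A(0,\rho)\lesssim\frac{\eps}{\rho|\log\eps|}+\eps\rho|\log\rho|\qquad\text{for }\rho<\tfrac12 .
\]
Choose first $\rho=16\vartheta$ small, and then $\eps_1$.
\end{proof}

\subsection{Coercivity near a Line}
From now on the slices $s_e$ and $m_e$ are taken with the cutoff $\zeta=\chi(x')$.

\begin{lemma}[Tension]\label{tension}
Let $u_n\to\lambda_\theta$ in $\Ms$, and write $\tau=W(0,4)$.

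(i) We have $W(0,2)\lesssim W(0,1)+J$.

(ii) Assume that $J=o(\tau)$ and $\tau\lesssim W(0,1)$. Then there is $a>0$ such that, along a subsequence, $S/\tau\rightharpoonup a\,e_3\otimes e_3\,\Hc|_L$ in $B_3$, and
\[
s_e(z)=m_e(z)+\big(a\,e\cdot e_3+o(1)\big)\tau\quad\text{uniformly for }|z|<\tfrac52,\ |e-e_3|\le\tfrac1{10}.
\]
\end{lemma}
\begin{proof}
For $|e-e_3|\le1/10$, Lemma \ref{slice} and Corollary \ref{off} give
\begin{equation}\label{osc}
\osc_{|z|<5/2}(s_e-m_e)\lesssim J .
\end{equation}
The set $\supp\chi\cap\{|x\cdot e|<1/4\}$ lies in $B_{1/2}$. So $\int_{-2}^2s_e\lesssim W(0,1)+J$ by \eqref{compare}. Adding this for three independent vectors $e$ bounds $\int_{B_2}\chi\sigma$. Corollary \ref{off} bounds $\int_{B_2}(1-\chi)\sigma$, and (i) follows.

For (ii), let $\bar S$ be a weak limit of $S/\tau$ in $B_3$. It is positive semidefinite, is supported on $L$ by Corollary \ref{off}, and is divergence free by \eqref{stress}. The test fields $\zeta(x)(x',0)$ give $\bar S_{11}+\bar S_{22}=0$, so only $\bar S_{33}$ can be nonzero. The fields $\zeta e_3$ then give $\bar S_{33}=a\Hc|_L$. We have $a>0$ because $\int_{B_1}\sigma\ge W(0,1)\gtrsim\tau$. The last assertion follows from this convergence and \eqref{osc}.
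\end{proof}

The next estimate is the source of the lower bound $8\pi$. The individual slices $m_e(z)$ may be much larger than $8\pi$, so a planar inequality cannot be applied slice by slice. We use instead that the tension is constant, and take the mass as a coordinate along the line.

\begin{proposition}[Coercivity below the critical density]\label{coer}
Let $0<\theta<8\pi$. There are $c,C>0$ and a neighborhood $\Uc$ of $\lambda_\theta$ in $\Ms$ with the following property. If $u\in\Uc$ is a density and $\vp=\Lambda(x_3)\chi(x'-\gamma(x_3))$, where $\gamma(0)=0$ and $\operatorname{Lip}\gamma\le1/100$, then
\[
F:=\int\vp u\Big(\log u-\frac12P\Big)\ge c\,W(0,8)-C\big(1+D(0,16)^{1/2}\big).
\]
\end{proposition}
\begin{proof}
Otherwise there are $u_n\to\lambda_\theta$ and $\vp_n$ with $F<W(0,8)/n-n(1+D(0,16)^{1/2})$. Since $F\ge-C-4\tau$, we have $1+D(0,16)^{1/2}=o(W(0,8))$. Lemma \ref{tension}(i) at the scales $1,2,4$ gives $W(0,8)\lesssim W(0,1)$. Thus Lemma \ref{tension}(ii) applies, and $\limsup F/\tau\le0$. As $\vp$ is Lipschitz and equals $\Lambda(x_3)$ for $|x'|\le1/30$,
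\begin{equation}\label{pot}
\frac12\int\vp uP=\iint\vp(x)\,d\Pi=\int\vp\sigma+O(1)=(a+o(1))\tau .
\end{equation}
We show that the entropy is larger than this. Fix a small $\alpha>0$.

\underline{Choice of a direction.} Average over the unit vectors $e$ with $|e-e_3|<\alpha$. Such a vector is orthogonal to $\omega$ only if $|\omega_3|\le\alpha$. Writing $\int m_e^2$ as a double integral against $\delta((x-y)\cdot e)$, we see that the average of $\int_{-1}^1m_e^2$ is at most
\[
C(\alpha)\iint_{B_2\times B_2}\one_{\{|\omega_3|\le\alpha\}}\,d\Pi\lesssim\int_{B_2}(S_{11}+S_{22})=o(\tau).
\]
Fix $e=e_n$ in this cap with $\int_{-1}^1m_e^2=o(\tau)$.

\underline{The mass coordinate.} Let $\Tc=\{|x'|<1/30,\ |x_3|<3/2\}$. Let $m(z)$ be the integral of $u\one_\Tc$ over $\{x\cdot e=z\}$, so that $m\le m_e$. Let $u^\sharp$ be the Hardy-Littlewood maximal function of $u\one_\Tc$. Put
\[
b(x,y)=\Big|\int_{x\cdot e}^{y\cdot e}m\Big|,\qquad\bar m(x,y)=\frac{b(x,y)}{|(x-y)\cdot e|},\qquad b_0(x)=(1+u^\sharp(x))^{-1/2}.
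\]
For fixed $x$, the map $y\mapsto\int_{x\cdot e}^{y\cdot e}m$ sends $u\one_\Tc\,dy$ to Lebesgue measure on an interval of bounded length containing $0$. Consequently
\begin{gather}
\int_{\Tc\cap\{b\ge b_0(x)\}}\frac{u(y)}{b(x,y)}\,dy\le\log(1+u^\sharp(x))+C,\label{log}\\
\int_{\Tc\cap\{b<b_0(x)\}}\frac{u(y)}{|x-y|}\,dy\le2+Cb_0(x)^2u^\sharp(x)\le C.\label{rest}
\end{gather}
In \eqref{rest} we separated $|x-y|\ge b_0$ from $|x-y|<b_0$.

Let $g(z)=(1-2\alpha-|z|)_+$, so that $g(x\cdot e)\le\vp(x)$ on $\Tc$. Let $\Pi'$ be the restriction of $g(x\cdot e)(\omega\cdot e)^2\,\Pi$ to the pairs in $\Tc\times\Tc$ with $b(x,y)\ge b_0(x)$. Pairs longer than $1/100$ have $\Pi$-measure $O(1)$. Shorter pairs whose segment meets $\{1/30\le|x'|\le1/10,\ |x_3|\le2\}$ have measure $O(J)$, by Corollary \ref{off}. Together with \eqref{rest}, this gives
\begin{equation}\label{cs0}
\iint d\Pi'=\int g\,s_e+o(\tau)\ge\big(a(1-C\alpha)-o(1)\big)\tau .
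\end{equation}

\underline{Two upper bounds.} Since $g$ is $1$-Lipschitz, $g(x\cdot e)\bar m$ is at most $b$ plus the average of $gm$ between $x\cdot e$ and $y\cdot e$. The convergence $u_n\to\lambda_\theta$ gives $b\le C|x-y|+o(1)$ uniformly, so $\iint b\,d\Pi=o(\tau)$. Moreover $\int gm\le\int\vp u\to\theta$. By Lemma \ref{tension}(ii) and the choice of $e$,
\begin{equation}\label{cs1}
\iint\bar m\,d\Pi'\le\int g\,m\,s_e+o(\tau)\le(a\theta+o(1))\tau .
\end{equation}
On the other hand, \eqref{log} gives
\begin{equation}\label{cs2}
8\pi\iint\frac{d\Pi'}{\bar m}\le\int\vp u\log(1+u^\sharp)+C\le\int\vp u\log u+C\log\tau .
\end{equation}
For the last step, apply Jensen's inequality to $\int\vp u\log((1+u^\sharp)/u)$. Wiener's $L\log L$ inequality and Lemma \ref{entropy} give the required bound $\int_{B_2}u^\sharp\lesssim\tau$.

By Cauchy-Schwarz, \eqref{cs0}--\eqref{cs2} imply
\[
\int\vp u\log u\ge\Big(\frac{8\pi}\theta(1-C\alpha)^2a-o(1)\Big)\tau .
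\]
For small $\alpha$, this and \eqref{pot} give $\liminf F/\tau>0$, a contradiction.
\end{proof}

\section{Rectifiability of the Blowup Set}\label{sec3}
From now on $u$ is the solution in Theorem \ref{main}. Since $\int u|v|\le(M\Dc)^{1/2}$ is integrable in time, $u(t)$ converges in the Wasserstein distance $W_1$ to a measure $u(T):=\mu$. For a bounded Lipschitz function $\psi$ and $s<t\le T$, the continuity equation and Cauchy-Schwarz give
\begin{equation}\label{transport}
\Big|\Big(\int\psi^2u(t)\Big)^{1/2}-\Big(\int\psi^2u(s)\Big)^{1/2}\Big|\le\int_s^t\Big(\int|\nabla\psi|^2u|v|^2\Big)^{1/2}dt' .
\end{equation}
In particular the second moment stays bounded. The total interaction energy $\Wc=\frac12\int u\Phi$ satisfies the virial identity $\Wc=3M-\int u\,x\cdot v$. Hence
\begin{equation}\label{WL2}
\Wc\in L^2(0,T).
\end{equation}
Define the scale-invariant dissipation
\[
N(x,t,r)=\int_{t-r^2}^t\int\frac{r^3\,u|v|^2}{(r+|y-x|)^4}\,dy\,ds .
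\]
Taking $\psi=r^{1/2}/(r+|y-x|)$ in \eqref{transport}, we get
\begin{equation}\label{AN}
\big|A(x,t,r)^{1/2}-A(x,s,r)^{1/2}\big|\le N(x,t,r)^{1/2}\qquad\text{for }t-r^2\le s\le t .
\end{equation}

\subsection{Density Bounds}
\begin{lemma}[Regularity criterion]\label{epsreg}
There is $\eps_*>0$ such that, if $r^2<t_0\le T$ and $A(x_0,t_0,r)+N(x_0,t_0,r)\le\eps_*$, then $u\le64r^{-2}$ on $B_{r/8}(x_0)\times(t_0-r^2/64,t_0)$.
\end{lemma}
\begin{proof}
Normalize $(x_0,t_0)=(0,0)$ and $r=1$, and put $\|(x,t)\|=\max\{|x|,|t|^{1/2}\}$. By the maximal inequality there is $\ell\in(1/4,1/2)$ such that, for every $h>0$, the integral of $u|v|^2$ over the part of $B_2\times(-1,0)$ where $|\|(x,t)\|-\ell|<h$ is at most $C\eps_*h$. Put $d(x,t)=\ell-\|(x,t)\|$.

Fix $(x,t)$ with $t<0$ and $d=d(x,t)>0$. Summing over dyadic annuli gives $N(x,t,\rho)\lesssim\eps_*$ for $\vartheta d\le\rho\le1/2$. Let $\delta<\eps_1/3$, and take $\eps_*$ small compared with $\delta$. Then $A(x,t,1/2)\le\delta$ by \eqref{AN}. Suppose that $A(x,t,\rho)\le\delta$ for some $\rho\in[d,1/2]$. Choose $t'\in(t-\vartheta^2\rho^2,t)$ with $D(x,t',\rho)\le\delta$. By \eqref{AN}, $A(x,t',\rho)\le2\delta$. Lemma \ref{decay} gives $A(x,t',\vartheta\rho)\le3\delta/10$, and then \eqref{AN} gives $A(x,t,\vartheta\rho)\le\delta$. By induction,
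\begin{equation}\label{whitney}
A(x,t,d(x,t))\lesssim\delta .
\end{equation}

Let $Q(s)$ be the maximum of $d^2u$ over $\bar B_\ell\times[-\ell^2,s]$. It is continuous for $s<0$, and $Q(-\ell^2)=0$. Suppose that $Q(s)\le1$ and $t\le s$. On $B_{d/2}(x)\times(t-d^2/4,t]$ we have $u\le4d^{-2}$. With \eqref{whitney}, this gives $|\nabla\Phi|\lesssim1/d$ on the cylinder of half the size. There we regard $\partial_tu=\Delta u-\nabla\Phi\cdot\nabla u+u\cdot u$ as a linear equation with bounded coefficients. The local $L^1$--$L^\infty$ estimate and \eqref{whitney} give $d^2u(x,t)\le C\delta$. For small $\delta$ we conclude that $Q(s)\le1/2$. By continuity this holds for all $s<0$.
\end{proof}

\begin{lemma}\label{dens}
The set $\Sigma$ is compact and has finite length. For $\Hc$-almost every $x\in\Sigma$,
\[
\lim_{r\to0}N(x,T,r)=0,\qquad0<\liminf_{r\to0}\frac{\mu(B_r(x))}r\le\sup_{r>0}\frac{\mu(B_r(x))}r<\infty .
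\]
Moreover $\mu=u_*\,dx+\theta\Hc|_\Sigma+\mu_0$, where $u_*$ is smooth outside $\Sigma$, the function $\theta$ is positive, and $\mu_0$ is carried by a subset of $\Sigma$ of zero length.
\end{lemma}
\begin{proof}
For fixed $r$, both $A(x,T,r)$ and $N(x,T,r)$ tend to $0$ as $|x|\to\infty$. So the closed set $\Sigma$ is bounded. Apply (G1) to the measure $(\int_{T-h}^Tu|v|^2dt)\,dx$ and let $h\to0$. Outside a set of zero length, we find that $r^{-1}\int_{T-r^2}^T\int_{B_r(x)}u|v|^2\to0$. Summing over dyadic annuli, we get $N(x,T,r)\to0$. By (G1) again, $\sup_r\mu(B_r(x))/r<\infty$ outside a set of zero length.

At the remaining points of $\Sigma$, Lemma \ref{epsreg} gives, for all small $r$,
\[
\frac{\eps_*}2\le A(x,T,r)\lesssim\sum_{j\ge0}2^{-j}\,\frac{\mu(B_{2^jr}(x))}{2^jr}.
\]
The tail of the series is uniformly small, so the lower density is positive. Also $\limsup_{r\to0}\mu(B_r(x))/r\gtrsim\eps_*$, and (G1) gives $\Hc|_\Sigma\le C\mu$. Outside $\Sigma$, parabolic regularity shows that $u(t)$ converges locally smoothly. The formula for $\mu$ is now the Lebesgue decomposition of $\mu|_\Sigma$ with respect to $\Hc|_\Sigma$.
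\end{proof}

We call a compact set $E\subset\Sigma$ of positive length \emph{uniform} if $\sup_{x\in E}N(x,T,r)\to0$ as $r\to0$, and if there are $c_0,C_0>0$ with
\[
c_0\min\{r,1\}\le\mu(B_r(x))\le C_0r\qquad\text{for all }x\in E,\ r>0 .
\]
By Egorov's theorem, every Borel subset of $\Sigma$ of positive length contains a uniform set. If $x_n\in E$ and $r_n\to0$, then $\mu_{x_n,r_n}$ is precompact in $\Ms$. By \eqref{transport} and \eqref{AN},
\begin{equation}\label{same}
\mu_{x_n,r_n}\to\nu\ \text{ and }\ 0<T-t_n\le r_n^2\quad\Longrightarrow\quad u(t_n)_{x_n,r_n}\to\nu\ \text{ in }\Ms .
\end{equation}

\subsection{The Convex Hull Property and Projections}
\begin{lemma}\label{hull}
Let $E$ be uniform, $x_n\in E$, $r_n\to0$ and $E_n=(E-x_n)/r_n$. Assume that $\mu_n:=\mu_{x_n,r_n}\to\nu$, and that $\mu_n(B_R\setminus E_n)\to0$ for every $R$. Then $Z=\supp\nu$ contains $0$, each $y\in Z$ is a limit of points of $E_n$, and $\nu(\bar B_\rho(y))\ge c_0\rho$ for all $y\in Z$ and $\rho>0$.

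Moreover, if $O$ is bounded and open, $y_0\in Z\cap O$ and $l$ is a linear function, then there is $y\in Z\cap\partial O$ with $l(y)\ge l(y_0)$.
\end{lemma}
\begin{proof}
The first assertions follow directly from the hypotheses. They imply that $Z$ has Lebesgue measure zero.

Suppose that the last assertion fails. After multiplying $r_n$ by a constant we may assume $O\subset B_2$. There are $\kappa>0$ and $b\in\R$ such that $\psi=l+\kappa|x|^2-b$ is positive at $y_0$ and negative on $Z\cap\partial O$. Choose $0\le\zeta\in C_c^\infty(O)$ equal to $1$ near the compact set $Z\cap\bar O\cap\{\psi\ge0\}$. Choose $t_n\in(T-r_n^2,T)$ such that the densities $u_n=u(t_n)_{x_n,r_n}$ have $D\to0$. They converge to $\nu$ by \eqref{same}.

Use $X=\zeta\nabla(\psi_+^3)$ in \eqref{stress}. The term containing $\nabla\zeta$ is supported in a compact set disjoint from $Z$, so it is bounded by Corollary \ref{off}. Since $\nabla^2(\psi_+^3)\ge6\kappa\psi_+^2I$, the integrals $\int\zeta\psi_+^2\sigma$ are bounded. By \eqref{compare} and Lemma \ref{entropy}, $\nu$ is absolutely continuous near $y_0$. This is impossible, because $y_0\in Z$ and $Z$ is a null set.
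\end{proof}

\begin{proposition}\label{rect}
The set $\Sigma$ is rectifiable.
\end{proposition}
\begin{proof}
Otherwise $\Sigma$ contains a purely unrectifiable uniform set $E$. By (G2) we can choose coordinates in which the projections $p_1(E),p_2(E),p_3(E)$ on the three axes are null. By (G1) there is $x_0\in E$ with $\mu(B_r(x_0)\setminus E)=o(r)$. Apply Lemma \ref{hull} with $x_n=x_0$ and a suitable sequence $r_n\to0$.

One of the sets $p_j(Z\cap\bar B_2)$ contains an interval $I$. Indeed, otherwise some box around $0$ would have a boundary disjoint from $Z$. Say $j=3$. Fix $R>3$ with $\nu(\partial B_R)=0$, and put
\[
E_n'=E_n\cap\bar B_R,\qquad\delta_n=\sup_{z\in I}\dist(z,p_3(E_n')),\qquad B^n=B_{R+\sqrt{\delta_n}} .
\]
Then $\delta_n\to0$, $\mu_n(B^n)\le C$ and $\mu_n(B^n\setminus E_n')\to0$. By the maximal inequality there is $z_n\in I\setminus p_3(E_n')$ such that, uniformly in $\rho>0$,
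\begin{equation}\label{slabs}
\mu_n\big(B^n\cap\{|x_3-z_n|<\rho\}\big)\le C\rho,\qquad\mu_n\big((B^n\setminus E_n')\cap\{|x_3-z_n|<\rho\}\big)\le o(1)\rho .
\end{equation}
Let $y_n\in E_n'$ realize $d_n=\dist(z_n,p_3(E_n'))\in(0,\delta_n]$. After passing to a subsequence and reflecting, $z_n=p_3(y_n)+d_n$.

Rescale again, with center $y_n$ and radius $d_n$. The images of $B^n$ exhaust $\R^3$, because $\sqrt{\delta_n}/d_n\to\infty$. By \eqref{slabs}, Lemma \ref{hull} applies to a limit $\nu'$ of these rescalings. Its support $Z'$ contains $0$ and misses $\{0<x_3<2\}$, and $\nu'(\{|x_3|<2\})<\infty$. By the lower bound on balls, $Z'\cap\{|x_3|\le1\}$ is bounded. So for $O=\{|x'|<R',\ |x_3|<1\}$ with $R'$ large, we have $Z'\cap\partial O\subset\{x_3=-1\}$. This contradicts Lemma \ref{hull} with $l=x_3$ and $y_0=0$.
\end{proof}

\section{Quantization of the Line Density}\label{sec4}
By Proposition \ref{rect}, (G1) and (G3), we have $\mu_{x,r}\to\theta(x)\Hc|_{L_x}$ in $\Ms$ as $r\to0$, for almost every $x\in\Sigma$. Call a uniform set $E$ \emph{regular} if this convergence is uniform on $E$, the function $\theta$ is continuous on $E$, and $E$ lies in an embedded $C^1$ arc with tangent $L_x$ at each $x\in E$. By the theorems of Egorov and Lusin, every Borel subset of $\Sigma$ of positive length contains a regular set. On such a set $\mu|_E=\theta\Hc|_E$, and \eqref{same} gives
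\begin{equation}\label{flat}
E\ni x_n\to x,\quad r_n\to0,\quad0\le T-t_n\le r_n^2\quad\Longrightarrow\quad u(t_n)_{x_n,r_n}\to\theta(x)\Hc|_{L_x}.
\end{equation}
In this section constants may depend on $E$ and on the solution.

\subsection{The Upper Bound}
\begin{proposition}\label{upper}
We have $\theta\le8\pi$ almost everywhere on $\Sigma$.
\end{proposition}
\begin{proof}
It suffices to find one point with $\theta\le8\pi$ in each regular set $E$.

\textbf{Step 1: Choice of the scale.} Let $E_1\subset E$ be a compact set of positive length on which $\mu(B_r(x)\setminus E)/r\to0$ uniformly. Since $\Dc+\Wc$ is integrable, there are $t_n\to T$ and $r_n\to0$ with
\[
\sqrt{T-t_n}=o(r_n),\qquad r_n^2\,(\Dc+\Wc)(t_n)\to0 .
\]
By Vitali's lemma and the bound $\mu(B_r(x))\le C_0r$ on $E_1$, there is $x_n\in E_1$ with $\int_{B_R(x_n)}u|v|^2(t_n)\le CR\,\Dc(t_n)$ for all $R>0$. We may assume that $x_n\to\bar x$ and $L_{\bar x}=L$. Write $\theta=\theta(\bar x)$.

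Let $R_n$ be the smallest number of the form $4^jr_n$, $j\ge0$, such that
\[
W(x_n,t_n,4R_n)\le(4R_n/r_n)^2 .
\]
Since $W(x_n,t_n,R)\le\Wc(t_n)/R$, it exists and tends to $0$. We now rescale with center $x_n$ and radius $R_n$. Let $u_n$, $\mu_n$, $E_n$ be the images of $u(t_n)$, $\mu$, $E$, and put $\eps=r_n/R_n$. Then $u_n$ and $\mu_n$ converge to $\lambda_\theta$, and $u_n$ satisfies
\[
\tau=W(0,4)\le16\eps^{-2},\qquad D=o(\eps^{-2}).
\]
As $\lambda_\theta$ is singular, Lemma \ref{entropy} forces $\eps\to0$. Hence $J=o(1/\eps)$, and the minimality of $R_n$ gives $W(0,1)>\eps^{-2}$. By Lemma \ref{tension}(ii), along a subsequence,
\begin{equation}\label{taut}
s_{e_3}(z)\gtrsim\eps^{-2}\qquad\text{for }|z|\le2 .
\end{equation}

\textbf{Step 2: The stress lies close to the curve.} The set $E_n\cap B_4$ lies on a graph $y(z)=(\gamma_n(z),z)$ with $\gamma_n(0)=0$ and $\operatorname{Lip}\gamma_n\to0$. Let $I_n=\{z\in(-2,2):y(z)\in E_n\}$. Since $\mu_n(B_3\setminus E_n)\to0$ and $\theta$ is continuous on $E$, we have $|I_n|\to4$. Put
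\[
h(x)=|x-y(x_3)|,\qquad w=\max\big\{\sqrt{T-t_n}/R_n,\ \eps^2\big\}=o(\eps).
\]
Consider $x\in\supp\chi$ with $x_3\in I_n$ and $h(x)\ge w$. By \eqref{flat}, the rescalings of $u_n$ with center $y(x_3)$ and radius $h(x)$ converge to $\lambda_\theta$, uniformly in such $x$. So there is a small fixed $c>0$ with $A(x,ch(x))\le\eps_0$. Lemma \ref{clear} gives $W(x,ch(x))\lesssim J$.

For $\rho\ge w$, those of these points with $\rho\le h<2\rho$ are covered by $O(1/\rho)$ balls $B_{ch(x)/2}(x)$. The pairs shorter than $c\rho/2$ contribute $O(\rho J)$ to the integral of $\sigma$ over each ball. All longer pairs together contribute $O(1/\rho)$. Multiplying by $\rho$ and summing dyadically, we obtain
\[
Q:=J+\int_{\{x_3\in I_n\}}\chi h\sigma\lesssim w\tau+J+\log\frac1w=o(1/\eps).
\]
Set $\kappa=(\eps/Q)^{1/2}$. Then $\kappa Q\to0$ and $\eps=o(\kappa)$. Choose $z_\pm\in I_n$ with $1<\pm z_\pm<2$ and
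\begin{equation}\label{ends}
\int_{\{x_3=z_\pm\}}\chi h\sigma\lesssim Q .
\end{equation}
We may assume that $z_\pm$ converge.

\textbf{Step 3: A virial identity around a chord.} Let $\xi(x)$ be the distance from $x$ to the line through $y(z_-)$ and $y(z_+)$. The direction $e$ of this line tends to $e_3$. Define
\[
\vr=\begin{cases}\xi^2/2,&\xi\le\kappa,\\ \kappa\xi-\kappa^2/2,&\xi\ge\kappa,\end{cases}\qquad\vp=(x_3-z_-)_+(z_+-x_3)_+ .
\]
The function $\vr$ is convex, with $|\nabla\vr|\le\kappa$ and $\Delta\vr\le2$. On the planes $x_3=z_\pm$ we have $\vr\le\kappa h$.

We use $X=\chi(\vp\nabla\vr-\vr\nabla\vp)$ in \eqref{stress}. This is allowed after mollifying $\vp$, since $S$ and $u_n$ are continuous. We have $|X|\lesssim\kappa$, and the symmetric part of $\nabla X$ is
\[
\chi\big(\vp\nabla^2\vr-\vr\,\vp''e_3\otimes e_3\big)+O(\kappa|\nabla\chi|),\qquad\vp''=-2\cdot\one_{(z_-,z_+)}+(z_+-z_-)(\delta_{z_-}+\delta_{z_+}).
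\]
The terms with $\nabla\chi$ and $\tilde v$ are $O(\kappa J)$, by Corollary \ref{off} and \eqref{force}. On the two end planes, the terms with $S_{33}$ are $O(\kappa Q)$ by \eqref{ends}, and those with $u_n$ have a favorable sign. Therefore
\begin{equation}\label{virial}
\int\chi\vp\,\nabla^2\vr:S+2\int_{\{z_-<x_3<z_+\}}\chi\vr\,S_{33}\le2\int\chi\vp\,u_n+o(1).
\end{equation}
Both terms on the left are nonnegative.

\textbf{Step 4: The filament follows the chord.} We have $\vr(y(x_3))\le\vr(x)+\kappa h(x)$. So \eqref{taut} and \eqref{virial} give
\[
\int_{I_n\cap(z_-,z_+)}\vr(y(z))\,dz\lesssim\eps^2=o(\kappa^2).
\]
It follows that $\mu_n(B_3\cap\{z_-<x_3<z_+,\ \xi>\kappa/2\})\to0$. Apply \eqref{transport} to $\psi=\zeta\min\{1,(2\xi/\kappa-1)_+\}$, where $\zeta\in C_c^1(B_3)$ is supported strictly between the limits of the end planes. Its right-hand side is at most $C(w/\kappa)N(x_n,T,R_n)^{1/2}\to0$. Hence $\int_{\{\xi\ge\kappa\}}\zeta^2u_n\to0$. If $\vp_\infty$ denotes the limit of $\vp$, we conclude that
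\[
g_n:=\vp^{1/2}u_n\one_{\{\xi<\kappa\}}\rightharpoonup\theta\vp_\infty^{1/2}\,\Hc|_L .
\]

\textbf{Step 5: Conclusion.} On the convex set $\{\xi<\kappa,\ z_-<x_3<z_+\}$ we have $\chi=1$ and $\nabla^2\vr=I-e\otimes e$. There $\vp$ is concave, so its average over $[x,y]$ is at least $(\vp(x)\vp(y))^{1/2}$. The first term of \eqref{virial} is thus at least
\[
\iint\frac{1-(\omega\cdot e)^2}{8\pi|x-y|}\,g_n(x)g_n(y)\,dx\,dy=\frac1{(2\pi)^3}\int\frac{(k\cdot e)^2}{|k|^4}\,|\hat g_n(k)|^2\,dk .
\]
Here we used that the kernel is $\partial_e^2|x|/8\pi$. The transforms $\hat g_n$ converge pointwise to a function of $k_3$ alone, and $\int_{\R^2}k_3^2|k|^{-4}dk'=\pi$. By Fatou's lemma and Plancherel's identity, \eqref{virial} yields
\[
\frac{\theta^2}{4\pi}\int\vp_\infty\,dz\le2\theta\int\vp_\infty\,dz .
\]
That is, $\theta\le8\pi$.
\end{proof}

\subsection{The Lower Bound}
\begin{proposition}\label{lower}
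We have $\theta\ge8\pi$ almost everywhere on $\Sigma$.
\end{proposition}
\begin{proof}
Suppose that $\theta<8\pi$ on a regular set $E$. Take $\bar x$ in the support of $\Hc|_E$, assume that $L_{\bar x}=L$, and fix $\theta=\theta(\bar x)<\theta_1<8\pi$. Shrink the neighborhood $\Uc$ of Proposition \ref{coer} so that, for a small fixed $c_1>0$, its elements satisfy
\begin{equation}\label{U}
\begin{gathered}
A(0,1)\le C,\qquad u(B_1)\le2\theta_1,\qquad\int_{\{|x'|<1/30\}}\Lambda(x_3)u\ge\theta/2,\\
A((x',0),c_1)\le\eps_*/2\quad\text{for }1/100\le|x'|\le1 .
\end{gathered}
\end{equation}
Replace $E$ by its intersection with a small closed ball around $\bar x$. Then $E=\{y(z):z\in K\}$, where $K$ is compact with $|K|>0$, $y(z)=(\gamma(z),z)$, and $\gamma:\R\to\R^2$ has a Lipschitz constant as small as we wish. If the ball and $\rho_0>0$ are small enough, \eqref{flat} gives
\begin{equation}\label{inU}
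u(t)_{y(z),\rho}\in\Uc\qquad\text{whenever }\sqrt{T-t}\le\rho\le\rho_0\text{ and }\dist(z,K)\le4\rho .
\end{equation}

Let $r_k=2^{-k}$ for $k\ge k_0$, with $k_0$ large. Choose $t_k\in(T-r_k^2,T-r_k^2/2)$ with $r_k^2\Dc(t_k)\le1$. We call $[t_k,t_{k+1}]$ the $k$-th \emph{stage}. The numbers $\delta_k=\int_{t_k}^{t_{k+1}}\Dc$ are summable.

\textbf{Step 1: Local energies.} Fix a stage and write $r=r_k$. Introduce the nodes $ir$, $i\in\mathbb Z$, and put
\begin{gather*}
y_i=y(ir),\qquad\Lambda_i(z)=\Lambda(z/r-i),\qquad\chi_k(x)=\chi\big((x'-\gamma(x_3))/r\big),\\
F_i=\int\chi_k\Lambda_i(x_3)\,u\Big(\log u-\frac12\Phi\Big),\qquad W_i=W(y_i,t,8r),\qquad D_i=D(y_i,t,16r).
\end{gather*}
Let $\dist(ir,K)\le4r$. By \eqref{U} and \eqref{inU}, the potential created in $B_{3r}(y_i)$ by the mass outside $B_{4r}(y_i)$ is at most
\[
\frac1{4\pi}\int_{4r}^\infty\frac{u(B_\rho(y_i))}{\rho^2}\,d\rho+C\le\frac{\theta_1}{2\pi}\log\frac1r+C .
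\]
Rescaling changes $\log u$ by $2\log(1/r)$, and $2-\theta_1/4\pi>0$. So Proposition \ref{coer} gives
\begin{equation}\label{Fi}
F_i\ge cr(k+W_i)-Cr\big(1+D_i^{1/2}\big).
\end{equation}
Put $\Psi=1+|\log u|+\Phi$. Lemma \ref{L2} at scale $2r$ and Cauchy-Schwarz give
\begin{equation}\label{flux}
\int_{B_{2r}(y_i)}u|v|\Psi\lesssim D_i^{1/2}\big(k+W_i+D_i^{1/2}\big).
\end{equation}
Since $E$ is uniform, $r^{-2}\int_{t_k}^{t_{k+1}}D_i\,dt\to0$ as $k\to\infty$, uniformly for these $i$. Finally, at the time $t_k$ we have $r\sum_iD_i\lesssim r^2\Dc(t_k)\le1$. So for any set $I$ of these nodes and any $c_i\in[0,1]$,
\begin{equation}\label{sumF}
\sum_{i\in I}c_iF_i(t_k)\ge c\,k\,r\sum_{i\in I}c_i-C\,(r\,\#I)^{1/2}.
\end{equation}

\textbf{Step 2: The receding cutoff.} Call a node \emph{active} if $\dist(ir,K)\le r$. Let $n_k$ be the number of nodes with $r<\dist(ir,K)\le4r$. The intervals of length $r$ centered at the latter nodes are disjoint and lie in $\{r/2<\dist(\cdot,K)<5r\}$. Hence $\sum_kr_kn_k<\infty$.

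We construct $\psi(z,t)=\sum_ic_i(t)\Lambda_i(z)$, with $c_i\in[0,1]$ vanishing at inactive nodes. At the time $t_{k_0}$, set $c_i=1$ at all active nodes. During a stage let
\begin{equation}\label{ode}
c_i'=-C_*r^{-2}D_i^{1/2}\sum_{j=i\pm1}(c_i-c_j)_+ ,
\end{equation}
where $C_*$ depends only on the constants in \eqref{Fi} and \eqref{flux}. This preserves the constraints on $c_i$. At the time $t_{k+1}$, expand $\psi$ in the hat functions of the next grid, and set the coefficients of the inactive nodes to zero. This \emph{reset} affects only nodes counted by $n_{k+1}$, and does not change $\psi$ on $K$.

Let $V_k$ be the total variation of $\psi$ at the start of the $k$-th stage, and let $q_i$ be the maximum of $|c_{i+1}-c_i|$ during the stage. By \eqref{ode}, $c_i$ changes by at most $a_k(q_{i-1}+q_i)$, where $a_k\to0$. Thus $\sum q_i\le V_k+4a_k\sum q_i$. For large $k_0$ we get
\[
\sum_iq_i\le\tfrac32V_k,\qquad r_{k+1}V_{k+1}\le\tfrac34r_kV_k+2r_{k+1}n_{k+1},\qquad V_{k_0}\le2n_{k_0}.
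\]
Therefore $\sum_{k\ge k_0}r_kV_k\lesssim\sum_{k\ge k_0}r_kn_k$. During a stage, $\int_K\psi$ decreases by at most $r_kV_k$. Initially $\psi=1$ on $K$. So, if $k_0$ is large,
\begin{equation}\label{survive}
\int\psi(z,t)\,dz\ge|K|/2\qquad\text{at all times}.
\end{equation}

\textbf{Step 3: The lateral region.} Let
\[
H_k=\big\{r/50\le|x'-\gamma(x_3)|\le r/5,\ \dist(x_3,K)\le3r\big\},\qquad\beta_k=r_k^2+\sup_{[t_k,t_{k+1}]}\int_{H_k}u .
\]
Apply \eqref{transport} to a cutoff in $|x'-\gamma(x_3)|/r$. It gives
\[
\beta_k^{1/2}\lesssim r_k+\mu\big(\{r_k/100\le|x'-\gamma(x_3)|\le r_k\}\big)^{1/2}+\sum_{j\ge k}2^{k-j}\delta_j^{1/2}.
\]
Hence $\sum_k\beta_k<\infty$. For $x\in H_k$ and $t$ in the stage, Lemma \ref{epsreg} applies at $(x,t)$ with radius $c_1r$, by \eqref{U}, \eqref{inU} and the uniformity of $E$. So $u(t)\lesssim r^{-2}$ on $B_{c_1r/8}(x)$, and consequently $\Phi(x,t)\lesssim k$. Since $|H_k|\lesssim r^2$,
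\begin{equation}\label{shell}
\int_{H_k}u\Psi^2\lesssim k^2\beta_k .
\end{equation}

\textbf{Step 4: The energy balance.} Let $\vp=\chi_k\psi(x_3,t)$ and $F_\vp=\int\vp u(\log u-\frac12\Phi)=\sum_ic_iF_i$. During a stage, the continuity equation gives
\[
F_\vp'=\sum_ic_i'F_i-\int\vp u|v|^2+\int uv\cdot\Xi,
\]
where
\[
\Xi(x)=\Big(1+\log u-\frac12\Phi\Big)\nabla\vp+\frac12\int\big(\vp(x)-\vp(y)\big)\nabla G(x-y)u(y)\,dy .
\]
The part of the last integral with $|x-y|<r/100$ is at most $\Phi(x)$ times the Lipschitz constant of $\vp$ on $B_{r/100}(x)$. The other part is $O(1/r)$ for every $x\in\R^3$. Indeed, $A(\cdot,t,r)\lesssim1$ on $\supp\vp$, and if $x^*$ is a point of $\supp\vp$ nearest to $x$, then $|x^*-y|\le2|x-y|$ for $y\in\supp\vp$. Hence
\[
|\Xi|\lesssim\frac1r+\frac\Psi r\one_{H_k}+\frac\Psi r\sum_i\sum_{j=i\pm1}(c_i-c_j)_+\one_{B_{2r}(y_i)} .
\]
After integration against $u|v|$ over the stage, the first two terms give $O(\delta_k^{1/2})$ and $O(k(\beta_k\delta_k)^{1/2})$, by \eqref{shell}. By \eqref{Fi}, \eqref{flux} and \eqref{ode}, the contribution of the third term to $F_\vp'$, added to $\sum c_i'F_i$, is at most
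\[
\sum_i\sum_{j=i\pm1}(c_i-c_j)_+\frac{D_i^{1/2}}r\Big[(C-cC_*)(k+W_i)+C(1+C_*)\big(1+D_i^{1/2}\big)\Big].
\]
We choose $C_*=C/c$, which removes the uncontrolled tension $W_i$. The time integral of what remains is $O(r\sum q_i)=O(r_kV_k)$.

At the time $t_{k+1}$, we first replace $\chi_k$ by $\chi_{k+1}$. This changes $\vp$ only in $H_k$, so it changes $F_\vp$ by $O(k\beta_k)$. The reset then increases $F_\vp$ by at most $C(r_{k+1}n_{k+1})^{1/2}$, by \eqref{sumF}. Altogether, with values taken after the resets,
\[
F_\vp(t_{k+1})-F_\vp(t_k)\le Ck(\beta_k+\delta_k)+o(1)\qquad\text{as }k\to\infty .
\]
Since $\beta_k+\delta_k$ is summable, $F_\vp(t_k)\le o(k)$. But \eqref{sumF} and \eqref{survive} give $F_\vp(t_k)\ge\frac12c|K|k-C$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Lemma \ref{dens} and Propositions \ref{rect}, \ref{upper} and \ref{lower} give the compactness and rectifiability of $\Sigma$, and the decomposition of $\mu$ with $\theta=8\pi$. Since $\mu$ has mass $M$, we get $8\pi\Hc(\Sigma)\le M$. Countably many regular sets cover almost all of $\Sigma$, so the behavior at the parabolic scale follows from \eqref{flat}.

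Finally, suppose that $\mu$ has an atom at $x$. By \eqref{transport}, the mass of $u(t)$ in $B_{\sqrt{T-t}}(x)$ stays bounded away from zero as $t\to T$. Then $\Wc(t)\gtrsim(T-t)^{-1/2}$, which contradicts \eqref{WL2}. So $\mu_0$ has no atoms. \qed

\appendix
\section{Appendix: Estimates and Measure-Theoretic Facts}
\subsection*{A Quadratic Estimate of the Potential}
\begin{lemma}\label{L2}
In the setting of Section \ref{sec2}, $\int_{B_1}u\,(P^2+\log^2u)\lesssim(1+Y)^2$.
\end{lemma}
\begin{proof}
We have $\log_+u\le P+\log(1+f)$, and $\int_{B_2}u\log^2(1+f)\lesssim Y$ by Lemma \ref{entropy}. So it suffices to bound the finite quantity $Q=\int d^2uP^2$, where $d(x)=(2-|x|)_+$. Put
\[
P_\rho(x)=\int\frac{\bar u(y)\,dy}{4\pi\max\{|x-y|,\rho\}}\lesssim\frac1\rho .
\]
Write $P(x)^2$ as a double integral and order the two points by their distance to $x$. This gives $Q\lesssim\iint d(x)^2P_\rho(x)\,d\Pi$, where $\rho$ is the scale of the pair. The pairs with $\rho>d(x)/10$ contribute $O(1)$. For the others, the weight $d^2P_\rho$ takes comparable values at $x$ and $y$. By symmetry we need only consider pairs with $u(y)\le u(x)$ and $\rho\le d(x)/9$.

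Fix $\eta,\kappa\in(0,1)$. By \eqref{sparse}, the sparse pairs contribute at most
\[
C\eta\int d^2uP\log(2+u/\eta)\le C\eta Q+C(\eta)Y .
\]
Let $\Pi(s)$ be the measure of the dense pairs whose weight exceeds $s$. By Vitali's lemma, their segments lie in $B_2\cap\bigcup_iB_{5\rho_i}(x_i)$, where the balls $B^i=B_{\rho_i}(x_i)$ are disjoint and, with $d_i=d(x_i)$,
\[
u(B^i)>\eta\rho_i,\qquad d_i^2P_{\rho_i}(x_i)>s,\qquad\rho_i\le d_i/9 .
\]
On $B^i$ we have $P\ge P_{\rho_i}(x_i)/2$, and hence $d^2P>s/4$.

Let $u'$ be the restriction of $u$ to $B_3\cap\{d^2P\le\kappa s\}$. Its part outside $B_{d_i/2}(x_i)$ has potential $O(1/d_i)$ at $x_i$. The other part is supported in $\{P\le4\kappa s/d_i^2\}$, and its potential at $x_i$ is at most twice that at the nearest point of its support. Thus $G*u'(x_i)\lesssim1/d_i+\kappa s/d_i^2$.

Apply \eqref{slab} to the projection of $\bigcup_iB_{5\rho_i}(x_i)$ on the direction $e$, and average over the unit sphere. The average of $S_{ee}$ is $\sigma/3$. The average of $u'(\{|(y-x_i)\cdot e|<5\rho_i\})$ is at most $C\rho_i\,G*u'(x_i)$. Using $\rho_i<u(B^i)/\eta$, we obtain
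\[
\Pi(s)\lesssim\frac1\eta\int_{\{d^2P>s/4\}}u\Big(Y+\frac1d+\frac{\kappa s}{d^2}\Big)+\int_{\{d^2P>\kappa s\}}u .
\]
Integrate over $s>0$ and use $\int_{B_2}uP\lesssim Y$. Together with the previous bounds, this gives
\[
Q\le C\Big(\eta+\frac\kappa\eta\Big)Q+C(\eta,\kappa)(1+Y)^2 .
\]
Choose first $\eta$ and then $\kappa$ small.
\end{proof}

\subsection*{Facts from Geometric Measure Theory}
\begin{itemize}
\item[(G1)] Let $\nu$ be a finite Borel measure. If $\limsup_{r\to0}\nu(B_r(x))/r\ge s>0$ at every point of a Borel set $B$, then $\Hc(B)\le C\nu(B)/s$ \cite[Theorem 6.9]{Mat}. In particular, this upper density is finite $\Hc$-almost everywhere, and vanishes $\Hc$-almost everywhere on any $\nu$-null set.
\item[(G2)] A Borel set of finite length is the union of a rectifiable and a purely unrectifiable Borel set. The projection of the latter on almost every line through the origin is null \cite[Theorems 15.6 and 18.1]{Mat}.
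\item[(G3)] If $\Sigma$ is rectifiable with finite length and $\theta>0$ is integrable on $\Sigma$, then $(\theta\Hc|_\Sigma)_{x,r}\rightharpoonup\theta(x)\Hc|_{L_x}$ as $r\to0$ for almost every $x\in\Sigma$ \cite[Theorem 2.83]{AFP}. Almost everywhere on the intersection of $\Sigma$ with a $C^1$ arc, $L_x$ is the tangent of the arc.
\end{itemize}

\end{document}
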